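\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mass}{\operatorname{mass}}
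\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{The Optimal Exponent in Degree Bounds for Rings of Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The universal denominator of a ring of invariants gives a lower bound for the degrees of its generators. For a reductive group of rank $r$ acting with weights of length at most $d$, this lower bound can be of order $d^r$. We prove an upper bound with the same exponent: over the complex numbers, the invariants are generated in degree $O(d^{r+\eps})$, whatever the dimension of the representation. In particular, the largest degree of a basic invariant of forms of degree $d$ in $n$ variables is $d^{n-1+o(1)}$ for every fixed $n$.
\end{abstract}
\maketitle

\section{Definitions and the main result}

Let $G$ be a reductive group of rank $r$ over $\C$. Fix a maximal compact subgroup $K$ and an invariant inner product on its Lie algebra $\fk$. This gives every weight of $G$ a length. All representations are rational and finite dimensional.

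\begin{definition}
For a representation $V$, let $\beta(V)$ be the smallest integer such that $\C[V]^G$ is generated in degree at most $\beta(V)$.
\end{definition}

Derksen \cite{D2} defined the {\bf universal denominator} of $\C[V]^G$ as the least common multiple of the denominators of the Hilbert series of its homogeneous ideals. By \cite[Theorem 1.10]{D2}, the cyclotomic polynomial $\phi_N$ divides it exactly when there is a vector outside the null cone at which every homogeneous invariant of degree not divisible by $N$ vanishes. Some generator is nonzero at such a vector, so $\beta(V)\geq N$ in that case.

\begin{example}\label{exlower}
Suppose that $G$ is connected and $r\geq1$. Let $e_1,\dots,e_r$ be a basis of the character lattice, and put $e_{r+1}=0$. For an integer $d\geq 2$ put $\omega_0=e_1$ and $\omega_i=e_{i+1}-de_i$ for $1\leq i\leq r$. Every integral relation among these weights is a multiple of $\sum_i d^{r-i}\omega_i=0$.

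Let $V_i$ be irreducible with extremal weight $\omega_i$, and choose $v_i\in V_i$ of weight $\omega_i$ with $\|v_i\|^2=d^{r-i}$. The moment map vanishes at $v=(v_0,\dots,v_r)\in V=\bigoplus V_i$, so $v$ is not in the null cone \cite{KN}. By restriction to the span of the $v_i$, a homogeneous invariant that is nonzero at $v$ has degree divisible by $N=1+d+\dots+d^r$. So $\phi_N$ divides the universal denominator and $\beta(V)>d^r$. (Closed orbits with toric symmetry are used for lower bounds in a similar way in \cite{DM}.)
\end{example}

For connected $G$, the comparison with a maximal torus in \cite[Theorems 3.4 and 5.1]{D2} shows that the universal denominator cannot give a lower bound of larger order. Our main result is that it predicts the correct exponent.

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $C=C(G,\eps)$ such that
$$\beta(V)\leq C\,d^{\,r+\eps}$$
for all $d\geq 1$ and all representations $V$ whose weights have length at most $d$.
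\end{theorem}

\begin{remark}
The history of degree bounds is surveyed in \cite{DK}. Jordan \cite{J} obtained $O(d^6)$ for binary forms, and Popov \cite{P} made Hilbert's method effective. Derksen \cite{D1} proved a general polynomial bound, which is $O(d^{2\dim G}\dim V)$ for a fixed group. For tori the exponent $r$ appears in Wehlau's bound by the volume of the weight polytope \cite{W}. For binary forms, Han \cite{H} recently showed that the universal denominator governs systems of parameters whose degrees are all at least $4d^3$. Our constant $C$ comes from compactness arguments and is not effective.
\end{remark}

\begin{remark}
Here is the plan of the proof. As in the method of Gordan and Jordan, we replace groups of factors of an invariant tensor by covariants with smaller weights. We must divide the weights by $L$ while dividing the number of factors by only $L^{r+\eps}$. For a torus this follows from the Steinitz lemma and the pigeonhole principle in $\R^r$. In general the factors behave like vectors in $\fk$, which has the wrong dimension. In Sections~\ref{secpackets} and~\ref{sectensors} we use the complex group to adjust all but $r$ directions at bounded cost. This leaves a small proportion of factors untreated. They are removed in Sections~\ref{secres} and~\ref{secred}, by an induction in which each factor $L$ that is lost lowers the rank of a certain subgroup.
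\end{remark}

The group $G$ is connected from now on, unless we say otherwise.

\section{Geometry of Kempf--Ness functions}\label{secpackets}

For $g=ke^{iY}$ with $k\in K$ and $Y\in\fk$, put $|g|=|Y|$. Then $|gh^{-1}|$ is the distance in the symmetric space $K\backslash G$.

\begin{definition}
Let $\cF$ be the set of plurisubharmonic functions $u:G\to\R$ with $u(e)=0$ and $|u(pg)-u(g)|\leq |p|$ for all $p,g\in G$. It is compact and metrizable for locally uniform convergence. The {\bf translate} of $u$ by $a\in G$ is $g\mapsto u(ga)-u(a)$.
\end{definition}

For example, $\sigma^{-1}\log(\|gv\|/\|v\|)$ lies in $\cF$ if $v$ belongs to a representation with weights of length at most $\sigma$.

Every $u\in\cF$ is left $K$-invariant, so $t\mapsto u(e^{itY}g)$ is convex. Hence $u$ is locally semiconvex on $G$. It is therefore strictly differentiable wherever it is differentiable. By Alexandrov's theorem \cite[Theorem 14.25]{V}, at almost every point $u$ has a Taylor expansion of order two and its differential is differentiable.

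For a pair $(u,p)$ with $u$ differentiable at $p$, write
$$f(g)=u(pg)-u(p),$$
and let $\zeta=\zeta(u,p)$ be the differential of $f$ at $e$. This is a real linear form on $\fg=\fk\oplus i\fk$. Convexity and $pe^\xi=e^{\operatorname{Ad}(p)\xi}p$ give
\begin{equation}\label{semiconvex}
|\zeta|\leq e^{C(1+|p|)},\qquad f(e^\xi)\geq\zeta(\xi)-e^{C(1+|p|)}|\xi|^2\quad(|\xi|\leq1),
\end{equation}
with $C$ depending only on $G$.

We smooth $u$ by putting
$$\tilde u(g)=\log\int_G e^{u(pg)-|p|^2}\,dp .$$
The function $\tilde u$ is smooth, left $K$-invariant and plurisubharmonic, and $\tilde u-u$ is bounded uniformly in $u$. Define $y(u)\in\fk$ by $\langle y(u),Y\rangle=d\tilde u_e(iY)$. It depends continuously on $u$, and $|y(u)|\leq1$ by convexity.

\begin{definition}
A measure $\mu$ on $\cF$ is {\bf balanced} if $\int y\,d\mu=0$. For $\cS\subseteq\cF$ let
$$\fn(\cS)=\{Y\in\fk\mid u(ge^{zY})=u(g)\text{ for all }u\in\cS,\ g\in G,\ z\in\C\}.$$
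The {\bf rank} of $\cS$ is the rank of the Lie algebra $\fn(\cS)$. The rank of a measure is the rank of its support.
\end{definition}

Being balanced and having rank at least $q$ are closed conditions for weak convergence of probability measures.

\begin{lemma}\label{liouville}
If $t\mapsto u(e^{itY})$ is bounded on $\R$, then $Y\in\fn(\{u\})$.
\end{lemma}
\begin{proof}
The function $z\mapsto u(ge^{zY})$ is subharmonic on $\C$ and differs from $u(e^{zY})$ by at most $|g|$. It is bounded, hence constant.
\end{proof}

\begin{lemma}\label{rebalance}
Let $\mu$ be a balanced probability measure, and suppose that $\supp\mu\cup\{u_0\}$ has rank at least $q$. Then either some limit of translates of $\mu$ is balanced and has rank greater than $q$, or some translate of $\supp\mu\cup\{u_0\}$ is the support of a balanced probability measure.
\end{lemma}
\begin{proof}
Let $\mathfrak t\subseteq\fn(\supp\mu\cup\{u_0\})$ be abelian of dimension $q$. Let $\mathfrak z$ be the orthogonal complement of $\mathfrak t$ in its centralizer in $\fk$. The function
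$$\Gamma(g)=e^{\tilde u_0(g)}+\int e^{\tilde u(g)}\,d\mu$$
is invariant under $K$ on the left and under $\exp(\mathfrak t_\C)$ on the right. Suppose that its restriction to $\exp(i\mathfrak z)$ has a minimum at $a$. By invariance, the gradient of $\Gamma$ at $a$ commutes with $\mathfrak t$ and is orthogonal to $\mathfrak t$, so it is zero. Translating $\mu+\delta_{u_0}$ by $a$ and giving it the density $e^{\tilde u(a)}$, we get the second alternative.

Otherwise, by convexity, $\Gamma$ is bounded on a ray $e^{itY}$, $t\geq0$, with $0\neq Y\in\mathfrak z$. Then $\tilde u$ is nonincreasing on the ray for all $u\in\supp\mu$. Since $\mu$ is balanced, all these functions are constant on it. So each point of the ray minimizes $\int\tilde u\,d\mu$, and the corresponding translates of $\mu$ are balanced. In a limit of them as $t\to\infty$, all functions are bounded on $e^{i\R Y}$. By Lemma~\ref{liouville}, the algebra $\fn$ of the limit contains $\mathfrak t\oplus\R Y$.
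\end{proof}

\begin{definition}
A {\bf packet} is a finite list of pairs $(u_j,p_j)$ as above, with coefficients $t_j>0$, such that the function $\Pi=\sum t_jf_j$ satisfies $\Pi\leq0$ on $K$. Its {\bf size} is $\sum t_j$. Its {\bf moment} $y(\Pi)\in\fk$ is given by $\langle y(\Pi),Y\rangle=\sum t_j\zeta_j(iY)$.
\end{definition}

Sums and positive multiples of packets are packets. We will see that packets of small moment produce covariants with small weights.

To construct packets, fix a probability measure $\mu$ on $\cF$ and a Borel set $\cS\subseteq\supp\mu$ of full measure. Let $H\subseteq K$ be the group of elements that preserve every $u\in\cS$ under right multiplication, and let $\fh$ be its Lie algebra. For $\cE\subseteq\cS$ let $Z(\cE)$ be the span of the forms $\zeta(u,p)$ with $u\in\cE$. Its annihilator is the Lie algebra of the right stabilizer of $\cE$ in $G$. Since the functions are locally Lipschitz, $Z(\cE)$ does not change if null sets of points $p$ are omitted.

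At an Alexandrov point put $h(\xi,\eta)=(\xi\eta u)(p)$, where $\xi,\eta\in\fg$ act as left invariant real vector fields. Then
\begin{equation}\label{hess}
h(\xi,\eta)-h(\eta,\xi)=\zeta([\xi,\eta]),\qquad h(\xi,\xi)+h(i\xi,i\xi)\geq0 .
\end{equation}
Let $\fs$ be the space of $\eta$ such that, for every $u\in\cS$, we have $h(\cdot,\eta)=0$ almost everywhere. It contains $\fh$. Call $(u,p)$ {\bf good} if $u\in\cS$, $p$ is an Alexandrov point, and $h(\cdot,\fs)=0$ there.

Choose a smooth right $H$-invariant map $X:K\to\fk$ with $X(e^\xi)=\xi$ for small $\xi\in\fk$ orthogonal to $\fh$. For a good pair define
$$\varphi(k)=\frac{f(k)-\zeta(X(k))}{\dist(k,H)^2}\qquad(k\in K\setminus H).$$
This function extends continuously to the compact space obtained from $K$ by replacing $H$ with its unit normal bundle. If $H=K$, all statements about $\varphi$ are vacuous.

\begin{lemma}\label{strict}
There are finitely many good pairs, positive weights $\nu_j$ and $c>0$ such that $\sum\nu_j\varphi_j\leq-c$ and $\sum\nu_j\zeta_j$ vanishes on $\fk$. If $\mu$ is balanced, we can arrange that $\sum\nu_j\zeta_j=0$. Any finite set of good pairs can be included.
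\end{lemma}
\begin{proof}
Choose $u$ at random according to $\mu$, and then $p$ with density proportional to $e^{u(p)-|p|^2}$. Then $\Ex[e^{f(g)}\mid u]=e^{\tilde u(g)-\tilde u(e)}$. So $\Ex\zeta$ vanishes on $\fk$, and it vanishes on $\fg$ if $\mu$ is balanced. Also $\Ex e^{f(k)}=1$ for $k\in K$, so
$$\Ex\varphi(k)=-\frac{\Ex\big(e^{f(k)}-1-f(k)\big)}{\dist(k,H)^2}.$$
This is continuous and negative on $K\setminus H$. As $k$ approaches $H$ in a unit normal direction $\xi$, Fatou's lemma bounds its upper limit by $-\frac12\Ex\zeta(\xi)^2<0$. Hence $\Ex\varphi(k)\leq-4c$ for some $c>0$.

By (\ref{semiconvex}), $\varphi$ is bounded below by an integrable function of $p$. So for large $n$ the mean of $\varphi$ over the event $\|\varphi\|_\infty+|\zeta|\leq n$ is at most $-3c$, and the mean of $\zeta$ over this event is as close to $\Ex\zeta$ as we like. These are means of a bounded random variable in a separable Banach space, so we can approximate them by finite positive combinations.

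Finally, $\zeta$ is not concentrated on a proper subspace of $Z(\cS)$. In the balanced case it has mean zero, so finitely many of its values span $Z(\cS)$ positively. In general the same holds for the restrictions to $\fk$. We include the prescribed pairs with small weights, and use small positive multiples of these values to correct $\sum\nu_j\zeta_j$.
\end{proof}

Taking for $\mu$ a point mass, we obtain the following.

\begin{corollary}\label{single}
For every $u\in\cF$ there is a packet of size $1$ that involves only $u$.
\end{corollary}

\begin{proposition}\label{packets}
Suppose that $\mu$ is balanced. Let $u_0\in\cS$ and $\cE\subseteq\cS$, and put $a=\rank\cE-\rank\cS$. There are a finite set of good pairs, a constant $C$, and a subspace $W_0\subseteq\fk$ containing the moments of all packets with functions in $\cE$, with the following property. For all integers $L,b\geq1$ and all $z\in W_0$ with $|z|\leq1$, there are packets $\Pi_1,\dots,\Pi_b$ on these pairs such that
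\begin{enumerate}
\item their total size is at most $CbL^a$;
\item $|y(\Pi_j)-z|\leq 1/(2L)$ for all $j$, and $|\sum_j y(\Pi_j)-bz|\leq1/(2L)$;
\item the coefficient of $(u,p)$ is an integer unless $u\in\cE$, and $u_0$ occurs in each packet with a coefficient at least $2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $Z=Z(\cS)$ and $\fn=\fn(\cS)$, and let $\fa$ be the center of $\fh$. Note that $\fn$ is an ideal of $\fh$. Take a combination as in Lemma~\ref{strict}. Include in it a pair with function $u_0$, pairs whose forms span $Z$, and pairs with functions in $\cE$ whose forms span $Z(\cE)$.

{\it Step 1: the space $\fs$.} The form $\bar h=\sum\nu_jh_j$ is symmetric by (\ref{hess}). On $\fk$ it is negative semidefinite with kernel $\fh$. If $\xi+iY\in\fs$ with $\xi,Y\in\fk$, then
$$0=\bar h(\xi-iY,\xi+iY)=\bar h(\xi,\xi)-\bar h(iY,iY)\leq\bar h(\xi,\xi)+\bar h(Y,Y).$$
So $\xi,Y\in\fh$ and $iY\in\fs$. By (\ref{hess}) again, $Z$ annihilates $i[\fh,Y]$. Thus $[\fh,Y]\subseteq\fn$, which means that $Y\in\fn+\fa$. We conclude that every element of $Z$ that vanishes on $i\fa$ vanishes on $\fs$.

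{\it Step 2: the spaces $W_0$ and $W$.} We identify a form that vanishes on $\fk$ with a vector in $\fk$, as in the definition of the moment. Let $W_0$ consist of the forms in $Z(\cE)$ that vanish on $\fk$.

Suppose that $Y\in\fa$ is orthogonal to $W_0$. Then $Z(\cE)$ annihilates $\xi+iY$ for some $\xi\in\fk$. After averaging over the identity component of $H$ we may assume $[\xi,Y]=0$. For $u\in\cE$ we get $u(e^{itY})=u(e^{t(\xi+iY)})=0$, so $Y\in\fn(\cE)$ by Lemma~\ref{liouville}. Hence the projection of $W_0$ to $\fa$ is the orthogonal complement of $\fa\cap\fn(\cE)$.

The same argument applies to $\cS$. So there is a space $W$ of forms vanishing on $\fk$, with $W_0\subseteq W\subseteq Z$, which has the same restriction to $i\fa$ as $Z$ and satisfies
$$\dim W/W_0=\dim(\fa\cap\fn(\cE))-\dim(\fa\cap\fn)\leq a .$$
The inequality holds because $\fa\cap\fn(\cE)$ and a Cartan subalgebra of $\fn$ span an abelian subalgebra of $\fn(\cE)$. By Step~1, the annihilator of $\fs$ maps onto $Z/W$.

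{\it Step 3: corrections modulo $W$.} The images of the essential values of the derivatives of the maps $p\mapsto\zeta(u,p)$ span the annihilator of $\fs$. So for suitable $u_1,\dots,u_s\in\cS$ the map
$$(p_1,\dots,p_s)\mapsto\textstyle\sum_l\zeta(u_l,p_l)\in Z/W$$
has surjective derivative on a set of positive measure. Shrink this set to a compact one on which the pairs are good, the map is Lipschitz, and all $\|\varphi\|_\infty$ and $|\zeta|$ are bounded. By the coarea formula the image has positive measure. By Steinhaus' theorem, the sum of two copies of the image contains a ball. A sum of more copies contains a ball of radius $\sum_j|\zeta_j|$. Write its center as the class of $-\sum c_j\zeta_j$.

For small $v\in W$ choose weights $\nu_j'$ near $\nu_j$ with $\sum\nu'_j\zeta_j=v$. Give the $j$-th pair the coefficient $\lfloor t\nu'_j+c_j\rfloor$, with $t$ large. Then add correcting pairs as above, with coefficient $1$, so that the total form lies in $W$. This form is $tv+O(1)$, and the corresponding sum of the functions $\varphi$ is at most $-ct/2+O(1)$. So we have a packet with integer coefficients.

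Letting $v$ run over the vertices of a simplex around $0$, we get packets $\Theta_l$ with moments in $W$, and numbers $\lambda_l>0$ with $\sum\lambda_ly(\Theta_l)=0$. By slightly changing coefficients of pairs with functions in $\cE$, we can add any small element of $W_0$ to the moment of $\Theta_1$, and it remains a packet.

{\it Step 4: the pigeonhole principle.} The moment of $\Theta(t)=\sum\lfloor t\lambda_l\rfloor\Theta_l$ is bounded. Let $t$ run over the first $C'bL^a$ multiples of a large constant. If $C'$ is large, there are $t_0<\dots<t_b$ among them whose moments are within $1/(2L)$ of each other modulo $W_0$. The packet $\Theta(t_j)-\Theta(t_{j-1})$ contains so many copies of $\Theta_1$ that we can change the orthogonal projection of its moment on $W_0$ to $z$. Call the result $\Pi_j$. The components orthogonal to $W_0$ telescope, which gives (b).
\end{proof}

\section{Invariant tensors and their limits}\label{sectensors}

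\begin{definition}
A {\bf state} consists of a finite set of {\bf variables} $x$ and a nonzero invariant tensor $w\in\bigotimes_xU_x$. Here each $U_x$ is a representation with a $K$-invariant Hermitian form, and comes with a {\bf bound} $\sigma(x)$ for the lengths of its weights. The {\bf mass} of a set of variables is the sum of their bounds.

To {\bf merge} a set $B$ with bound $\tau$ is to replace it by one variable of bound $\tau$. Its representation is the sum of the isotypic components of $\bigotimes_{x\in B}U_x$ whose highest weights have length at most $\tau$, and $w$ is replaced by its projection. This is allowed only if the projection is nonzero.
\end{definition}

Merging with $\tau\geq\mass(B)$ is always allowed and does not change $w$. We call this {\bf bundling}. Since $w$ is invariant, $B$ can be merged with bound $\tau$ if and only if its complement can. We may also add {\bf dummies}, which are variables with $U_x=\C$ and any bound.

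A {\bf later} state is one obtained by merging and by adding dummies. It is described by a family of sets of variables, any two of which are nested or disjoint. The corresponding projections commute. We may therefore {\bf reopen} a merged set, that is, delete it from the family, and we still have a state.

We will take several successive limits, and it is convenient to do so in a countably saturated nonstandard extension (see \cite{G}). States, and all sets of variables, are internal. The group $G$ is standard. The notation $O(Y)$ means at most a standard multiple of $Y$, and $o(Y)$ means an infinitesimal multiple of $Y$. The letter $c$ denotes positive standard constants. We often use overspill and underspill: an internal property of all large standard integers holds for all small enough infinite ones, and an internal property of all infinite integers holds for some standard one.

Fix infinite powers of two $\sigma_0\leq\Delta$. A {\bf class} is a set of variables with a common bound, which is a power of two between $\sigma_0$ and $\Delta$. Put $G_N=\{g\in G\mid |g|\leq N\}$.

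\begin{definition}
Distinct variables $x_1,\dots,x_k$ {\bf $N$-realize} $u_1,\dots,u_k\in\cF$ if for every $p\in G_N^k$ there is a linear operator $T$ on the tensor product of the other factors such that $v=(1\otimes T)w$ is nonzero and
$$\log\frac{\|gv\|}{\|pv\|}\leq\sum_j\sigma(x_j)\Big(u_j(g_j)-u_j(p_j)+\frac1N\Big)\qquad\text{for all }g\in G_N^k .$$
Here $g_j$ acts on the factor $U_{x_j}$.

Let $R_1,\dots,R_s$ be disjoint classes with bounds $\sigma_1,\dots,\sigma_s$, where $s$ is standard. An {\bf $N$-model} for them is a tuple of probability measures $\mu_1,\dots,\mu_s$ on $\cF$ with the following property: whenever $u_j\in\supp\mu_{i_j}$ and $\sum_j\sigma_{i_j}\leq N\Delta$, the list $(u_j)$ is $N$-realized by variables $x_j\in R_{i_j}$. A {\bf model} is a standard tuple that is an $N$-model for all standard $N$.
\end{definition}

The rank of a tuple is the rank of the union of the supports. It is balanced for weights $\alpha_i>0$ if $\sum\alpha_i\mu_i$ is balanced. The distance between tuples is the maximum of the distances between their entries, in a fixed metric for weak convergence.

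Under weak convergence, the support of the limit lies uniformly close to the approximating supports. So a limit of $N$-models with $N\to\infty$ is a model, and so is the standard part of an $N$-model with $N$ infinite. Translates of models are models, because $w$ is invariant. Finally, an $N$-model for subsets of the classes that are still untouched in a later state is also an $N$-model in the original state.

\begin{lemma}\label{existence}
Suppose that $\Delta=O(\sigma_0)$, that the classes $R_i$ are infinite, that their masses are proportional to standard weights $\alpha_i>0$, and that the other variables carry an infinitesimal part of the mass. Then there is a balanced model.
\end{lemma}
\begin{proof}
Fix a standard $N$, and put $\delta=1/(8N)$ and $k=N\Delta/\sigma_0$. Choose a finite $\delta$-net $\Omega$ in $G_N$ containing $e$, and put $\gamma=\log(2|\Omega|)/(\delta\sigma_0)$. Assign an element $\omega_x\in\Omega$ to each of the $n$ variables in the classes, and put $\omega_x=e$ for the other variables. Give an assignment probability proportional to
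$$\|\omega w\|^\gamma\,\theta^{\#\{x\,\mid\,\omega_x\neq e\}},$$
where $\theta>0$ is standard and small. Given all the other coordinates, no value of $\omega_x$ has infinitesimal probability, and the probability that $\omega_x\neq e$ tends to $0$ with $\theta$, uniformly.

We use the pinning argument of \cite{M,RT}. Choose variables $x_1,x_2,\dots$ in the classes uniformly and independently. Let $H_t$ be the entropy of $\omega_{x_{t+1}}$, given all the $x_j$ and $\omega_{x_1},\dots,\omega_{x_t}$. These numbers decrease and lie in $[0,\log|\Omega|]$. So $H_t-H_{t+k}=o(1)$ for some $t=o(n)$. Given the first $t$ coordinates, the expected relative entropy of the next $k$ with respect to the product of their marginals is $\sum_{j<k}(H_t-H_{t+j})=o(1)$. Hence we can fix the values of at most $t$ coordinates so that, by Pinsker's inequality, all but an infinitesimal proportion of the tuples of length at most $k$ are independent up to factors $1+o(1)$. We condition on these values from now on.

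For a variable $x$ in the classes whose coordinate has not been fixed, put
$$u_x(g)=\frac1{\gamma\sigma(x)}\log\Ex\Big[\frac{\|g\,\omega w\|^\gamma}{\|\omega w\|^\gamma}\ \Big|\ \omega_x=e\Big],$$
where $g$ acts on $U_x$ only. Then $u_x\in\cF$. Apart from the factor $\theta$, the probability of $\omega_x=g$ is proportional to $e^{\gamma\sigma(x)u_x(g)}$.

Take a nearly independent tuple $I$, and let $\omega'$ denote the other coordinates. For $p,g\in\Omega^I$ we get
$$\Ex\Big[\frac{\|g\,\omega'w\|^\gamma}{\|p\,\omega'w\|^\gamma}\ \Big|\ \omega_I=p\Big]\leq2\exp\Big(\gamma\sum_{x\in I}\sigma(x)\big(u_x(g_x)-u_x(p_x)\big)\Big).$$
Divide by the exponential and sum over $g$. We find one value of $\omega'$ for which $v=\omega'w$ satisfies the inequality in the definition for all $g\in\Omega^I$, with $\delta$ in place of $1/N$. Passing from $\Omega$ to $G_N$ adds $4\delta$.

Divide $\cF$ into finitely many standard cells of diameter at most $\delta$ on $G_N$, and choose a standard function in each. Let $\mu_i$ give this function the standard part of the proportion of $x\in R_i$ with $u_x$ in the cell. Every list of at most $k$ cells of positive measure is represented by a nearly independent tuple. So $(\mu_i)$ is an $N$-model.

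Now let $|Y|\leq N$, and let $m_x$ be the derivative at $t=0$ of $\log\|\omega e^{itY}w\|$, where $e^{itY}$ acts on $U_x$ only. We have $m_x=O(\sigma(x))$, with a constant independent of $\theta$. By invariance of $w$, the sum of the $m_x$ over all variables is zero. Convexity and Jensen's inequality give $\sigma(x)u_x(e^{iY})\geq\Ex[m_x\mid\omega_x=e]$. Normalize $\sum\alpha_i=1$ and put $\mu=\sum\alpha_i\mu_i$. Summing over $x$, we get $\int u\,d\mu\geq-2\delta$ on $G_N$ if $\theta$ is small enough.

Letting $N\to\infty$ gives a model with $\int u\,d\mu\geq0$. The smooth function $\int\tilde u\,d\mu$ on the complete manifold $K\backslash G$ is then bounded below, so its gradient tends to zero along some sequence of points. A limit of the corresponding translates is a balanced model.
\end{proof}

The next lemma turns packets into covariants.

\begin{lemma}\label{realize}
Suppose that we are given a model, an infinite power of two $D\leq\Delta$, and a standard list of packets $\Pi_1,\dots,\Pi_b$. Suppose that each of their terms $(u,p)$ is assigned to a class $R_i$ with $u\in\supp\mu_i$ and $\sigma_i\leq D$, and that its coefficient $t$ is an integer unless $\sigma_i=o(D)$.

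Then there are disjoint sets $B_1,\dots,B_b$, where $B_j$ consists of $\lfloor tD/\sigma_i\rfloor$ variables of $R_i$ for each term of $\Pi_j$, with the following property. For every standard $\eta>0$ we can merge each $B_j$ with bound $(|y(\Pi_j)|+\eta)D$, and then their union with bound $(|\sum_j y(\Pi_j)|+\eta)D$.
\end{lemma}
\begin{proof}
By overspill, the required list is $N$-realized for some infinite $N$. Let $p$ be the tuple of the points in the packets, and take $v$ as in the definition. Let the $j$-th factor of $G^b$ act on the variables of $B_j$, and put
$$\Phi(g)=\langle pgv,pv\rangle/\|pv\|^2\qquad(g\in G^b).$$
Then $\Phi(e)=1$, and $\log|\Phi(g)|\leq D(\sum\Pi_j(g_j)+o(1))$ on standard compact sets.

Choose a standard regular function $P$ on $G^b$ with $P(e)=1$ and $|P|<1$ elsewhere on $K^b$. For a small standard $\theta>0$ put
$$\Psi=\Phi P^{\lfloor\theta D\rfloor},\qquad F(g)=\sum_j\Pi_j(g_j)+\theta\log|P(g)| .$$
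Since $\Psi(e)=1$ and $\Psi$ is a sum of matrix coefficients with weights $O(D)$, its norm in $L^2(K^b)$ is at least $D^{-O(1)}$.

On $K^b$ the function $F$ has its only maximum at $e$, and it is strictly differentiable there. Put $y=(y(\Pi_j))_j$. For a standard unit vector $Y\in\fk^b$ and small standard $t$ we get
$$\max_{k\in K^b}F(ke^{itY})\leq t\langle y,Y\rangle+O(\theta|t|),$$
since the maximum is attained at points that tend to $e$ with $t$. Here and below the constants do not depend on $\theta$.

Let $A_Y$ be the self-adjoint generator of right translation by $e^{itY}$. It has norm $O(D)$ on the representation generated by $\Psi$. We have shown that
$$\|e^{tA_Y}\Psi\|\leq e^{D(t\langle y,Y\rangle+O(\theta|t|))}\|\Psi\|$$
for both signs of $t$. Chebyshev's inequality for the spectral measure gives
$$\|(A_Y-D\langle y,Y\rangle)\Psi\|=O(\theta D)\|\Psi\| .$$

So $\Psi$ is an approximate eigenvector, with error $O(\theta D^2)$, of the Casimir operators of the $b$ factors and of the diagonal. The approximate eigenvalues are $D^2|y(\Pi_j)|^2$ and $D^2|\sum y(\Pi_j)|^2$. These operators commute. Hence $\Psi$ has a nonzero joint isotypic component whose highest weights satisfy the stated bounds, with $O(\sqrt\theta)$ in place of $\eta$. Multiplication by $P^{\lfloor\theta D\rfloor}$ moves highest weights by $O(\theta D)$, so the same holds for $\Phi$. As $\Phi$ is a matrix coefficient of $v$, it holds for $v$, and therefore for $w$.
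\end{proof}

\begin{corollary}\label{merge}
There is a standard integer $C_0$ with the following property. Let $\tau\geq C_0$, and let $S$ be a set of variables with bounds at most $\tau$, whose complement has mass $Y$. If $|S|\tau\geq C_0(\tau+Y)$, then some set of at least $2$ and at most $C_0$ variables of $S$ can be merged with bound $\tau$.
\end{corollary}
\begin{proof}
By underspill we may assume that $C_0$ is infinite. Raise the bounds in $S$ to $\tau$, and take $\sigma_0=\Delta=\tau$. Lemma~\ref{existence} gives a balanced model for $S$. Apply Proposition~\ref{packets} with $\cE=\emptyset$, $L=b=1$ and $z=0$, and then Lemma~\ref{realize}.
\end{proof}

By repeating this, we can merge $S$ into variables of bound $\tau$ whose total mass is at most $C_0(\tau+Y)$. We say that we {\bf compress} $S$ with bound $\tau$.

\begin{lemma}\label{sample}
Let $S$ consist of $n$ variables of bound $\sigma\geq1$, and let its complement have mass $Y$. For $1\leq k\leq n$, some $k$ variables of $S$ can be merged with bound $O(kY/n+\sigma\sqrt k)$.
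\end{lemma}
\begin{proof}
Let $c(I)$ be the expected value, in the unit vector $w/\|w\|$, of the Casimir operator acting on $I\subseteq S$. It is a sum of terms that involve one or two variables. So its average over the sets of size $k$ is at most
$$\frac kn\sum_{x\in S}c(\{x\})+\frac{k^2}{n^2}c(S)=O\Big(k\sigma^2+\frac{k^2Y^2}{n^2}\Big).$$
The eigenvalue for the highest weight $\lambda$ is at least $|\lambda|^2$.
\end{proof}

\section{Reservoirs}\label{secres}

\begin{definition}
Let $\alpha=(\alpha_1,\dots,\alpha_s)$ consist of positive integers with sum $|\alpha|$. A {\bf $q$-reservoir} of type $(\alpha,N)$ is a union $R$ of disjoint nonempty classes $R_1,\dots,R_s$, with masses proportional to $\alpha$, such that no $N$-model lies within distance $1/N$ of a tuple that is balanced for $\alpha$ and has rank greater than $q$.
\end{definition}

By underspill, this holds for some standard $N$ as soon as there is no balanced model of rank greater than $q$. Subsets of the classes with the same proportions form a $q$-reservoir of the same type, in every later state in which they are untouched. In the lemmas below the type is standard.

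Suppose that all bounds in $R$ are at most a power of two $\sigma$. A {\bf package} is a subset that has mass $\alpha_i\sigma$ in each $R_i$. We divide $R$ into packages, after discarding mass $O(\sigma)$. Discarded variables always stay in the state.

\begin{lemma}\label{stuck}
Let $R$ be a $q$-reservoir, and let $\tau$ be a power of two with $\sigma\leq\tau\leq\Delta$. There are standard $k\geq2$ and $\delta>0$ with the following property. In a later state, let $R'$ consist of untouched subsets of the classes of $R$, and let $A$ be another class, of bound $\tau$. Suppose that no set consisting of between $2$ and $k$ variables of $A$, together with variables of $R'$ of mass at most $k\tau$, can be merged with bound $\tau$. Then no $k$-model for $(R',A)$ lies within distance $1/(2k)$ of a tuple $(\mu_1,\dots,\mu_s,\mu_A)$ of rank at least $q$ with
$$\Big|\sum_i\alpha_i\int y\,d\mu_i\Big|\leq\delta .$$
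\end{lemma}
\begin{proof}
By compactness it suffices to prove this with $\delta=0$ and distance $1/k$. By underspill we may then take $k$ infinite. If the assertion fails, there is a model of rank at least $q$ for which $\mu=\sum\alpha_i\mu_i/|\alpha|$ is balanced. Choose $u_0\in\supp\mu_A$ and apply Lemma~\ref{rebalance}. The first alternative is impossible, because $R$ is a $q$-reservoir. In the second, Proposition~\ref{packets} with $\cE=\emptyset$ gives a packet of moment at most $\frac12$ in which the translate of $u_0$ occurs at least twice. Lemma~\ref{realize}, applied to the translated model with $D=\tau$, gives a forbidden merge.
\end{proof}

\begin{lemma}\label{load}
Suppose that a reservoir consists of $\theta Y/\sigma$ packages, where $\theta$ and $Y/\sigma$ are infinite, and that the other variables have mass at most $Y$. Then we can merge at most half of the packages into between $cY/\sigma$ and $Y/\sigma$ variables of bound $O(\sigma)$, each of which contains at least $c\theta$ packages. The constants depend only on $G$ and $\alpha$.
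\end{lemma}
\begin{proof}
Bundle each package with a power of two $\tau\leq2|\alpha|\sigma$ as bound. As long as possible, apply Corollary~\ref{merge} to the set of those resulting variables that contain at most $\theta$ packages. At most $Y/\sigma$ variables contain more than $\theta$ packages. So we end with $O(Y/\sigma)$ variables, each containing at most $C_0\theta$ packages. For small $c$, those with fewer than $c\theta$ packages hold at most half of the total. So at least $Y/(2C_0\sigma)$ of them contain $c\theta$ packages or more. Keep $\lfloor Y/(2C_0\sigma)\rfloor$ of these and reopen all the others.
\end{proof}

\begin{definition}
Let $\sigma_0\leq\sigma\leq D\leq\Delta$ be powers of two. A {\bf $q$-position of scale $D$} is a state whose variables are divided into four parts:
\begin{itemize}
\item a $q$-reservoir $R$ with bounds at most $\sigma$;
\item $n\geq1$ {\bf marks} of bound $\sigma$;
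\item {\bf ordinary} variables, whose bounds are powers of two not exceeding $D$;
\item {\bf exceptional} variables, of total mass $E$.
\end{itemize}
It has {\bf quality} $Q$ if $E\geq QD$ and $\mass(R)$ is at least $Q$ times the mass of all the other variables.
\end{definition}

Discarded marks and discarded reservoir variables become ordinary.

\begin{lemma}\label{trim}
In a position of infinite quality $Q$, put $Y=E+n\sigma$. For $j_1,j_2\leq\sqrt Q\,Y/\sigma$, we can merge two disjoint sets of $j_1$ and $j_2$ packages with bounds $o(Y)$. We can then compress the other packages and the ordinary variables, with bound $D$, to mass at most $2C_0Y$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{sample} twice to the bundled packages. Since $\sigma\leq D\leq Y/Q$, the bounds are $O(Y/\sqrt Q+Q^{1/4}\sqrt{Y\sigma})=o(Y)$. Then use Corollary~\ref{merge}.
\end{proof}

If we take $j_2=0$ and reopen the first set afterwards, we say that we {\bf trim} the reservoir to $j_1$ packages.

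\section{Reduction of the weights}\label{secred}

We can now lower the scale of a position. Either we keep many of the marks, or we find a reservoir of smaller rank.

\begin{proposition}\label{reduction}
Let $0\leq q'\leq q$, the type $(\alpha,N)$ and $\eps>0$ be standard. There is a standard $C$ with the following property. Let $\sigma_0$, $Q$ and $M$ be infinite, and take a $q$-position of this type, of quality $Q$, with $D\geq C\sigma$. Then there is a later state, with a set of exceptional variables of mass $E'$, in which one of the following holds.
\begin{enumerate}
\item The state is a $q$-position of the same type, of scale $D/L$ with $2\leq L\leq C$, and of quality $Q^{1/3}$. Its reservoir and its marks are subsets of the old ones. It has at least $nL^{-(q-q')-\eps}$ marks, and $E'\leq M^CE$.
\item The nonexceptional variables form a $(q'-1)$-reservoir $R'$ of mass at least $ME'$, with bounds at most $D$, and of type $(\alpha',N')$ with $|\alpha'|,N'\leq C$. Each variable in the first class $R_1'$ contains at least $n/(C|R'_1|)$ old marks.
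\end{enumerate}
In both cases the old exceptional variables are untouched and remain exceptional, and the bounds of the new ones are powers of two not exceeding $D$.
\end{proposition}

\begin{proof}
We use induction on $q-q'$. The conclusion is internal and becomes weaker as $C$ grows. If no standard $C$ worked, overspill would give a position with $D/\sigma$, $\sigma_0$, $Q$ and $M$ infinite for which the conclusion fails for all standard $C$. So we may assume that $D/\sigma$ is infinite, and we may let $C$ depend on the position. It is enough to obtain (a) with $5\eps$ in place of $\eps$.

\medskip
{\it Step 1: storing the reservoir in the marks.} Put $X=n\sigma$. Trim the reservoir to $\lfloor\sqrt Q(X+E)/\sigma\rfloor$ packages. The ordinary variables now have mass $O(X+E)$. If $X\leq E$, declare them exceptional. Then (a) holds with $L=2$.

So assume $X>E$. Apply Lemma~\ref{load}, keep $n_0\geq cn$ of the resulting variables, where $n_0\leq n$, and bundle each of them with one mark. We get $n_0$ {\bf loaded marks}, whose common bound is a power of two $\tau=O(\sigma)$. Each contains one old mark and at least $c\sqrt Q$ packages. Discard the other marks. The remaining reservoir has mass at least $c\sqrt Q\,X$.

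\medskip
{\it Step 2: merging the marks as far as possible.} Take $k$ and $\delta$ from Lemma~\ref{stuck}. We merge the loaded marks into {\bf clusters} of bound $\tau$, starting with one cluster for each loaded mark. The load of a cluster is the number of loaded marks in it. When there are $m$ clusters, call a cluster {\bf light} if its load is at most $2n_0/m$. As long as possible, merge between $2$ and $k$ light clusters, together with reservoir variables of mass at most $k\tau$, into one cluster. This uses mass $O(X)$ from the reservoir, and we discard mass $O(X)$ more to restore its proportions. Let $m$ be the final number of clusters.

Suppose that $m\tau\leq M^jE$ for some standard $j$. Compress, with bound $D$, everything except the clusters and the exceptional variables. The result has mass $O(m\tau+E)$, and we declare it exceptional. Reopen the clusters and the loaded marks. We recover $n_0$ old marks, and the packages stored with them form a reservoir of mass at least $c\sqrt Q\,X$. Everything else has mass $O(X)$, and all nonexceptional bounds are at most $\sigma$. So (a) holds for a large standard $L$.

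From now on we assume that $m\tau>M^jE$ for all standard $j$. At least $m/2$ clusters are light. All loads are at most $2kn_0/m$, so at least $m/(4k)$ clusters have load at least $n_0/(2m)$. Choose a class $A$ of light clusters and a disjoint class $B$ of clusters with load at least $n_0/(2m)$, each of size $m_1=\lfloor m/(8k)\rfloor$. Discard the other clusters. Bundle $A$ and $B$ into $m_1$ {\bf pairs}, and put $X_1=2\tau m_1$.

With the pairs as marks, and $2\tau$ in place of $\sigma$, we have a $q$-position of infinite quality. The conclusion of Lemma~\ref{stuck} holds for its reservoir and the class $A$, and it continues to hold for untouched subsets of them.

A {\bf continuation of depth $L$}, for standard $L$, will mean a later $q$-position of scale $D/L$ and of infinite quality with the following properties. Its reservoir and its marks are subsets of the present ones, and it keeps a noninfinitesimal proportion of the pairs. Its exceptional variables are as in the last sentence of the proposition and have mass $o(X_1)$. The present position is a continuation of depth $1$.

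\medskip
{\it Step 3: a reservoir of smaller rank.} Fix a standard integer $\Lambda\geq(5C_0+2)/\delta$. Take a continuation of depth $L$ with $m'$ pairs. After discarding $o(m')$ pairs, we may assume that $D/L$ divides $m'\tau$. Trim the reservoir to $\Lambda m'$ packages. Add dummies so that the ordinary variables form a class of bound $D/L$ and mass $5C_0m'\tau$. Reopen the pairs.

The surviving parts of $B$ and $A$, the ordinary variables and the classes of the reservoir now have masses proportional to $(1,1,5C_0,2\Lambda\alpha)$. Since $|y|\leq1$, a tuple that is balanced for these weights satisfies the inequality in Lemma~\ref{stuck}. Hence these classes form a $(q-1)$-reservoir of type $((1,1,5C_0,2\Lambda\alpha),2k)$. This type does not depend on the continuation.

If $q'=q$, the case $L=1$ gives (b). So assume $q'<q$, and put $a=q-q'-1$.

\medskip
{\it Step 4: continuations of large depth.} We show that either (b) holds, or there are continuations of arbitrarily large standard depth $L$ with at least $m_1L^{-(q-q')-3\eps}$ pairs.

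Apply Lemma~\ref{trim} to the position of Step~2, with $j_1/m_1$ infinite and $j_2=\Lambda m_1$. Let $P$ be the first set of packages. Its complement can be merged with bound $o(X_1)$. Do this temporarily, reopen $P$, and compress it with bound $D$ to a set $P'$ of mass $o(X_1)$. Then reopen the complement, the second set of packages and the pairs.

Call the nonexceptional variables outside $P'$ {\bf active}. They consist of the classes of the second set of packages, the classes $A$ and $B$, and one class of bound $D$. All but the last of these have bounds $o(D)$, and we call them {\bf fine}.

An {\bf $(L,b)$-group} is a set of active variables of mass at most $bL^{a+\eps}D$, divided into $b$ blocks and a free part. The free part must consist of at least $bL^{-1-\eps}D/\tau$ variables from each of $A$ and $B$. A family of disjoint groups is {\bf admissible} if we can merge all their blocks with bound $D/L$, and then each group with bound $D$. Put
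$$\nu(L,b)=\big\lceil X_1/(bL^{a+2\eps}D)\big\rceil .$$

Fix any large standard $j_0$ with $\sum_{j\geq j_0}2^{-j\eps}\leq\frac14$. We consider $L=2^j$ for $j=j_0,j_0+1,\dots$ in turn.

Suppose that, for every standard $b$, the current state has an admissible family of $\nu(L,b)$ groups. By overspill this holds for some infinite $b$ with $bD=o(X_1)$. Merge the blocks and the groups. The groups then have total mass $o(X_1)$. So we can compress the other active variables with bound $D$ to mass $o(X_1)$, and we declare them exceptional. Reopen $P'$ and the groups, but not the blocks. The blocks have mass $O(X_1)$. Take $P$ as the reservoir, and form new pairs from the free parts. There are at least $m_1L^{-a-1-3\eps}$ of them. This is a continuation of the required kind. (Here and below it does not matter how $A$ is matched with $B$.)

Otherwise, choose a standard $b_j$ for which there is no such family. Merge a maximal admissible family of $(L,b_j)$-groups, together with their blocks. The resulting variables form a new active class $J_j$ of bound $D$. Both the mass used and the mass of $J_j$ are at most $2^{-j\eps}X_1$. Go on to $j+1$.

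Assume that the second case occurs for all standard $j\geq j_0$. By saturation and overspill, the sequence of states extends up to an infinite index, with the same estimates for the masses. Take its last state. List the original active classes and the $J_j$ with $j$ standard. Let $\alpha^*_i$ be the standard part of the remaining mass of the $i$-th class divided by $X_1$, and omit the classes with $\alpha_i^*=0$. No fine class is omitted. The sum of the $\alpha_i^*$ is the standard part of the total mass divided by $X_1$.

For a large standard $l$, choose a unit of mass $(1+o(1))X_1/l^2$ that is a multiple of $D$. From the $i$-th class, for $i\leq l$, select $\lceil l^2\alpha^*_i\rceil-1$ units, if this number is positive. Bundle all the other nonexceptional variables into one more class of bound $D$, and fill it up with dummies to a positive whole number of units. Its share of the mass tends to $0$ as $l\to\infty$. If for some $l$ these classes have no balanced model of rank at least $q'$, then they form a $(q'-1)$-reservoir. With the selected part of $B$ as the first class, (b) holds.

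If there is no such $l$, a diagonal subsequence gives measures $\mu_i$ for all the listed classes. Any finitely many of them form a model, and $\sum\alpha_i^*\mu_i$ is balanced and has rank at least $q'$. Let $\cS$ be the union of the supports, and let $\cE$ be the union of the supports for the fine classes. By the choice of $\Lambda$, the measures for the reservoir classes satisfy the inequality in Lemma~\ref{stuck}. So $\rank\cE\leq q-1$, and therefore $\rank\cE-\rank\cS\leq a$.

Apply Proposition~\ref{packets}. Its finite set of pairs involves only finitely many classes, and we assign the functions in $\cE$ to fine classes. By Corollary~\ref{single}, there is a packet $\Pi_0$ which is the sum of a packet of size $1$ for $A$ and a packet of size $1$ for $B$. Take $j$ large, and put
$$L=2^j,\qquad b=b_j,\qquad z=-2L^{-1-\eps}y(\Pi_0).$$
We get packets $\Pi_1,\dots,\Pi_b$ with moments at most $3/(4L)$ and total size $O(bL^a)$, where the constant is independent of $j$. Together with $2bL^{-1-\eps}\Pi_0$, they have total moment at most $1/(2L)$. So Lemma~\ref{realize} gives an admissible $(L,b_j)$-group. For large $j$ it uses only variables that existed before step $j$ and were never merged afterwards. This contradicts the maximality at step $j$, and Step~4 is complete.

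\medskip
{\it Step 5: a reservoir at a small scale.} Assume that (b) fails. Let $\rho$ be the largest integer with $q'\leq\rho\leq q-1$ for which there are continuations of arbitrarily large depth $L$ with at least
\begin{equation}\label{count}
m_1L^{-(q-\rho)-3\eps}
\end{equation}
pairs. It exists by Step~4. Take such a continuation with $L$ large. In Steps 5 and 6, the constants $c$ and $C_1$ do not depend on $L$.

If $\rho=q-1$, apply Step~3. If $\rho<q-1$, apply the induction hypothesis for $(q,\rho+1)$ repeatedly. In place of $M$ use an infinite number so small that the exceptional mass stays $o(X_1)$ for any standard number of steps. If (a) occurred every time, we would get continuations satisfying (\ref{count}) with $\rho+1$ in place of $\rho$. So (b) occurs at some point. The continuation at that point still satisfies (\ref{count}), and we rename its depth $L$.

In both cases the nonexceptional variables now form a $\rho$-reservoir $R'$ with bounds at most $D/L$. Its type lies in a finite set that does not depend on $L$. The exceptional mass is $o(\mass(R'))$. Each variable of $R_1'$ contains at least $cnL^{-(q-\rho)-3\eps}/|R'_1|$ loaded marks.

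\medskip
{\it Step 6: removing the new exceptional variables.} Apply Lemma~\ref{load} to $R'$, with $D/L$ in place of $\sigma$ and with the exceptional mass as $Y$. Take the resulting variables as marks. Declare all exceptional variables ordinary, except for the original ones. This gives a $\rho$-position of scale $D$ and of infinite quality. Its marks have a common bound between $D/L$ and $C_1D/L$. Any proportion $\lambda$ of them contains at least $c\lambda nL^{-(q-\rho)-3\eps}$ loaded marks.

Since $\rho-q'<q-q'$, we can apply the induction hypothesis for $(\rho,q')$, with the given $M$. We repeat this as long as the scale is large enough, which takes a standard number of steps. An occurrence of (b) would give (b) for the original position. So (a) occurs every time. We end at a scale $D'$ with $D/L\leq D'\leq C_1D/L$, after enlarging $C_1$. The surviving marks contain at least
$$cnL^{-(q-\rho)-3\eps}L^{-(\rho-q')-\eps}=cnL^{-(q-q')-4\eps}$$
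loaded marks. The exceptional mass is at most $M^jE$ for some standard $j$, and so it is $O(X)$.

Reopen the surviving marks until these loaded marks are variables. All nonexceptional variables have bounds at most $D'$. Compress those that are not loaded marks, with bound $D'$, to mass $O(X)$. Finally reopen the loaded marks. We recover the old marks in them, and packages of the original reservoir whose mass is at least a positive standard multiple of $\sqrt Q\,X$. This is a $q$-position of scale $D'$ and quality $Q^{1/3}$. If $L$ was chosen large enough, it has at least $n(D/D')^{-(q-q')-5\eps}$ marks. So (a) holds.
\end{proof}

\section{Degree Bounds for Reductive Groups}

We return to standard statements. In this section $d$ is a power of two.

\begin{proposition}\label{step}
For every $\eps>0$ there is a constant $C$ with the following property. Take a state with $n$ variables of bound $d\geq C$. For some power of two $L$ with $2\leq L\leq C$, its variables can be merged into at least $nL^{-r-\eps}-C$ nonempty sets of bound $d/L$ and one further set of bound $Cd$.
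\end{proposition}
\begin{proof}
By underspill we may assume that $C$, and hence $d$, is infinite. We use the group $G\times\C^\star$, which has rank $r+1$. Give each variable the $\C^\star$-weight $d$, and regard it as ordinary, with bound $D=\Delta=2d$. Let $h$ be a large standard power of two, and put $\sigma=\sigma_0=d/h$. Add $nh$ marks, which are one-dimensional, trivial for $G$, and of $\C^\star$-weight $-\sigma$. The tensor is now invariant under $G\times\C^\star$.

Choose infinite $Q$ and $M$ with $M^jQ=o(C)$ for all standard $j$. Add exceptional dummies of mass $QD$. Add also a large enough class of dummies of bound $\sigma$, which is vacuously an $(r+1)$-reservoir. We have a position of quality $Q$.

Apply Proposition~\ref{reduction} with $q=r+1$, $q'=0$ and $\eps/2$ repeatedly, until the scale is $D/L'$ with $L'$ larger than a prescribed standard number. This is possible if $h$ is large enough. Alternative (b) never occurs: a $(-1)$-reservoir has no balanced model, while Lemma~\ref{existence} would provide one.

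The surviving marks have total $\C^\star$-weight at most $-nd(L')^{-r-1-\eps/2}$. The exceptional variables have mass $o(Cd)$. Each ordinary variable has a single $\C^\star$-weight, which is at most $2d/L'$. The weights add up to zero, so at least $\frac12n(L')^{-r-\eps/2}-C$ ordinary variables have positive weight. Each of them contains an original variable. Now forget $\C^\star$, the marks and the dummies, bundle the exceptional variables, and put $L=L'/2$.
\end{proof}

\begin{corollary}\label{split}
For every $\eps>0$ there are constants $C_1,C_2$ with the following property. In every state with $n$ variables of bound $d$, at least
$$\frac n{C_1d^{r+\eps}}-C_2\log_2d$$
disjoint nonempty sets can be merged simultaneously with bound $0$.
\end{corollary}
\begin{proof}
Let $d_0$ be a large constant. Only finitely many irreducible representations have weights of length at most $d_0$. By Hilbert's finiteness theorem and Weyl's polarization theorem \cite{Wy}, there is $C_1\geq1$ such that $\beta(V)\leq C_1$ for all direct sums $V$ of them. So for $d\leq d_0$ the space $(\bigotimes U_x)^G$ is spanned by products of invariants in at most $C_1$ variables each. The tensor $w$ is not orthogonal to all of these products, which proves the assertion in this case.

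For $d>d_0$ apply Proposition~\ref{step}. Project the variable of bound $Cd$ onto an irreducible summand in such a way that the tensor stays nonzero. The highest weight of this summand is a sum of at most $C'$ dominant weights of length at most $d/L$, where $C'$ is a constant. Embed the summand in the tensor product of the corresponding irreducible representations, and regard these as new variables.

Now all variables have bound $d/L$, and we use induction on $d$. At most $C'$ of the resulting sets contain a new variable. The others can be merged with bound $0$ in the original state. This proves the assertion with $C_2=C+C'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $G$ is connected and that $d$ is a power of two. Let
$$n\geq C_1d^{r+\eps}(2+C_2\log_2d).$$
By Corollary~\ref{split}, no nonzero invariant in $(V^\star)^{\otimes n}$ is orthogonal to all products of two invariants in complementary nonempty sets of factors. So these products span the invariants. The map $(V^\star)^{\otimes n}\to\C[V]_n$ is surjective on invariants. Hence every invariant of degree $n$ is a polynomial in invariants of smaller degree. Since $\eps$ is arbitrary, the theorem follows for connected groups.

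In general, apply Noether's bound to the finite group $G/G^\circ$ acting on $\C[V]^{G^\circ}$. This multiplies the constant by the index of $G^\circ$.
\end{proof}

\begin{corollary}\label{covariants}
Let $G$ be connected, and let $U$ be a maximal unipotent subgroup. If the weights of $V$ have length at most $d$, then the algebra of covariants $\C[V]^U$ is generated in degree at most $C(G,\eps)\,d^{r+\eps}$.
\end{corollary}
\begin{proof}
We have $\C[V]^U\cong(\C[V]\otimes\C[G]^U)^G$. The algebra $\C[G]^U$ is finitely generated, so it is a quotient of $\C[V_0]$ for a fixed representation $V_0$. Apply Theorem~\ref{main} to $V\oplus V_0$.
\end{proof}

\section{Degree Bounds for Forms}

Let $\SL_n$ act on the space $V_{n,d}$ of forms of degree $d$ in $n$ variables. Example~\ref{exlower} used reducible representations, but the exponent is already attained by these classical ones.

\begin{theorem}
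For $n\geq2$, $d\geq3$ and $\eps>0$ we have
$$(d-1)^{n-1}\leq\beta(V_{n,d})\leq C(n,\eps)\,d^{\,n-1+\eps}.$$
The upper bound also holds for the joint invariants and covariants of any number of forms of degree at most $d$.
\end{theorem}
\begin{proof}
The upper bounds follow from Theorem~\ref{main} and Corollary~\ref{covariants}. For the lower bound consider
$$F=x_1^{d-1}x_2+x_2^{d-1}x_3+\dots+x_{n-1}^{d-1}x_n+x_n^d .$$
At a critical point of $F$, the equations $x_i\,\partial F/\partial x_i=0$ show successively that all $n$ monomials vanish. So $x_n=0$, and the partial derivatives then give $x_{n-1}=\dots=x_1=0$. Hence the discriminant is nonzero at $F$.

Take a homogeneous invariant of degree $N>0$ that is nonzero at $F$. It contains a torus invariant monomial in the coefficients of the $n$ terms of $F$. Let $a_1,\dots,a_n$ be its exponents. Then $m=Nd/n$ is an integer, and
$$(d-1)a_1=m,\qquad a_{i-1}+(d-1)a_i=m\quad(2\leq i\leq n-1).$$
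By induction, $(d-1)^ia_i=ms_i$ with $s_i\equiv\pm1\pmod{d-1}$. So $(d-1)^{n-1}$ divides $m$, and therefore it divides $N$. Thus $\phi_{(d-1)^{n-1}}$ divides the universal denominator, and $\beta(V_{n,d})\geq(d-1)^{n-1}$.
\end{proof}

The discriminant has degree $n(d-1)^{n-1}$. So, up to a factor $d^{o(1)}$, no basic invariant of forms has larger degree than the discriminant. The bound of \cite{D1} gives the exponent $2n^2+n-3$ here. Our proof does not decide whether the factor $d^\eps$ can be removed for a single form.

\end{document}
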